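\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\End}{\operatorname{End}}
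\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pH}{{}^{\mathfrak p}H}

\begin{document}

\title[The Shafarevich conjecture for elliptic surfaces]
{The Shafarevich conjecture for irregular elliptic surfaces with sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Shafarevich conjecture for elliptic surfaces with a section over curves of positive genus. Over a number field there are only finitely many such surfaces with given base genus $g\geq 1$, given $\chi(\cO)\geq 1$, and good reduction outside a given finite set of places. Only the surface is assumed to have good reduction, so its singular fibres may collide modulo any prime. We use the $p$-adic method of Lawrence--Venkatesh and Lawrence--Sawin. In place of a big monodromy theorem, we prove a twisted infinitesimal Torelli theorem and show that the monodromy groups of different twists are independent.
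\end{abstract}

\maketitle

\section{Introduction}

\subsection{Description of the problem}

Throughout, $K$ is a number field, $G_K$ is its absolute Galois group, and $S$ is a finite set of places of $K$ containing the infinite ones. For a finite place $v$ we write $\cO_v$ for the ring of integers of the completion $K_v$.

\begin{definition}
An {\bf elliptic surface} over a field is a smooth projective geometrically connected surface $X$, together with a morphism $f:X\to C$ onto a smooth projective curve and a section $\sigma$, such that the generic fibre of $f$ is an elliptic curve and no geometric fibre contains a $(-1)$-curve. Its {\bf type} is the pair $(g,n)$, where $g$ is the genus of $C$ and $n=\chi(\cO_X)$.
\end{definition}

One has $n\geq 1$ exactly when $f$ has a singular fibre. In that case $X$ has irregularity $g$ and geometric genus $n+g-1$. If also $g\geq 1$, then $X$ is minimal of Kodaira dimension one, and $f$ is its Albanese fibration. Since any two sections differ by a translation, two such elliptic surfaces are isomorphic as soon as the underlying surfaces are.

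\begin{definition}
A smooth projective surface $X$ over $K$ has {\bf good reduction} at $v$ if $X_{K_v}$ is the generic fibre of a smooth proper algebraic space over $\cO_v$.
\end{definition}

The {\bf Shafarevich conjecture} for a class of varieties asserts that only finitely many members of the class, with given numerical invariants, are defined over $K$ and have good reduction outside $S$. We consider it for elliptic surfaces of type $(g,n)$ with $g,n\geq 1$.

The difficulty is that good reduction of $X$ does not keep the singular fibres apart. Two fibres of type $I_1$ may merge into a fibre of type $I_2$ modulo $v$ while the surface stays smooth. So the auxiliary curves one would like to use, such as the covers of $C$ branched along the discriminant, can have bad reduction at arbitrary primes.

\subsection{Previous work}

Faltings \cite{F} proved the conjecture for curves and abelian varieties. For surfaces it is known in several cases, among them del Pezzo surfaces (Scholl \cite{Sc}), K3 surfaces (Andr\'e \cite{An2}, She \cite{Sh}), Enriques surfaces (Takamatsu \cite{T}), and certain surfaces smoothly fibred over a curve (Javanpeykar \cite{J}). These proofs reduce the problem to unit equations or to the theorems of Faltings. The Kuga--Satake construction, which makes this reduction for K3 surfaces, is not available when $p_g\geq 2$.

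Lawrence and Venkatesh \cite{L-V} introduced a method based on $p$-adic period maps. It shows that integral points on the base of a family with big monodromy are not Zariski dense. To obtain finiteness one has to apply it on every subvariety of the moduli space. Lawrence and Sawin \cite{L-S} achieved this for hypersurfaces in abelian varieties. They twisted the cohomology by characters of finite order, and controlled the monodromy of the twists by means of the convolution of perverse sheaves. Kr\"amer and Maculan \cite{K-M}, using the big monodromy theorem of \cite{JKLM}, treated a large class of varieties which embed in their Albanese variety with ample normal bundle. These two works are the closest to ours.

They do not apply to elliptic surfaces, whose Albanese image is a curve. To our knowledge the conjecture was not known for any type $(g,n)$ with $g,n\geq 1$ and $p_g\geq 2$.

\subsection{The strategy}

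If the conjecture fails, the surfaces with good reduction are Zariski dense in the base $B$ of some non-trivial family. As in \cite{L-S}, we pull the family back to the maximal abelian \'etale cover of $C$ of a large prime exponent $\ell$. Its second cohomology splits into pieces $H_\chi$, indexed by characters, whose ranks are bounded independently of $\ell$. By a lemma of Faltings, the resulting Galois representations have finitely many semisimplifications. Following \cite{L-V}, we want to deduce that the $p$-adic periods lie in a subvariety of large codimension, which contradicts the Ax--Schanuel theorem.

We know nothing about $B$, and we do not compute the monodromy of $H_\chi$. We prove only two things about it in Section \ref{twisted}: for most $\chi$ the Hodge filtration of $H_\chi$ moves, and for most pairs of characters the two monodromy groups are independent.

This suffices because we semisimplify the \emph{algebra spanned by the monodromy group}, rather than the cohomology itself. On this algebra the Hodge filtration is defined by a cocharacter of the adjoint monodromy group. An elementary lemma (Lemma \ref{linalg}) then shows that a positive proportion of the characters impose at least one condition each on the periods. No numerical hypothesis on the Hodge numbers is needed.

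Finally, because singular fibres collide, our points need not be $p$-integral on $B$ for any $p$. We use Artin's simultaneous resolution to extend the $p$-adic period map across the locus of collisions.

\subsection{The result}

\begin{theorem}\label{main}
Let $g\geq 1$ and $n\geq 1$. Up to $K$-isomorphism there are only finitely many elliptic surfaces of type $(g,n)$ over $K$ with good reduction outside $S$.
\end{theorem}

The base curve is not fixed, there is no restriction on the singular fibres, and the $j$-invariant may be constant. The proof is not effective. It also says nothing about the case $g=0$, since $\PP^1$ has no \'etale covers. The statement becomes false if good reduction is replaced by potentially good reduction (Remark \ref{potential}).

\section{Preliminaries}

We collect here the results on periods, perverse sheaves and Galois representations that we need, and prove a lemma on filtrations.

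\subsection{Variations of Hodge structure}\label{vhs}

Consider a polarizable integral variation of Hodge structure on a smooth irreducible complex variety $B$. Let $H$ be its complexified fibre at a point $b_0$, with Hodge filtration $F$, and let $\mu$ be the cocharacter which acts on $H^{a,b}$ with weight $a$. Let $M\subset GL(H)$ be the identity component of the Zariski closure of the monodromy group.

By Deligne and Andr\'e \cite{D}, \cite{An1}, the group $M$ is semisimple and normalized by $\mu$. Moreover the germ $\Psi_\CC$ at $b_0$ of the period map takes values in the flag variety $\check D=M\cdot F$. We use the Ax--Schanuel theorem of Bakker and Tsimerman in the following form (see \cite{B-T} and \cite[\S 9]{L-V}).

\begin{theorem}\label{AS}
Let $Y\subset\check D$ be a closed subvariety of codimension greater than $\dim B$. Then the germ $\Psi_\CC^{-1}(Y)$ is contained in a proper Zariski closed subset of $B$.
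\end{theorem}

\subsection{Perverse sheaves on abelian varieties}

Let $A$ be a complex abelian variety and put $\Pi(A)=\Hom(H_1(A,\ZZ),\CC^*)$. A character $\chi\in\Pi(A)$ defines a local system $\LL_\chi$ of rank one. For a constructible complex $\cK$ we set $\omega_\chi(\cK)=H^0(A,\cK\otimes\LL_\chi)$. We call a subset of $\Pi(A)$ {\bf thin} if it lies in a finite union of sets $\{\chi:\chi(u)=c\}$, with $0\neq u\in H_1(A,\ZZ)$ and $c\in\CC^*$.

The next two theorems are due to Kr\"amer and Weissauer \cite{K-W}; for the fibre functor $\omega_\chi$ see also \cite[\S 3]{L-S}.

\begin{theorem}\label{GV}
If $P$ is a perverse sheaf on $A$, then $H^i(A,P\otimes\LL_\chi)=0$ for all $i\neq 0$ and all $\chi$ outside a thin set.
\end{theorem}

In particular $\omega_\chi(\cK)=\omega_\chi(\pH^0\cK)$, functorially in $\cK$, for $\chi$ outside a thin set depending on $\cK$. We write $*$ for convolution, and $P^\vee$ for the pull-back by $-1$ of the Verdier dual of $P$.

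\begin{theorem}\label{tannaka}
Let $P$ be a semisimple perverse sheaf and $R=\pH^0(P*P^\vee)$. Assume that for each simple summand $Q$ of $P$ the cohomology of $Q\otimes\LL_\chi$ is non-zero and concentrated in degree $0$. Then the K\"unneth formula and Poincar\'e duality identify
$$\omega_\chi(P*P^\vee)=\omega_\chi(R)=\End\omega_\chi(P),$$
and there is an algebraic group $G_\chi\subset GL(\omega_\chi(P))$ such that:
\begin{enumerate}
\item the commutant of $G_\chi$ in $\End\omega_\chi(P)$ is $\End(P)$;
\item $G_\chi$ acts on $\omega_\chi(Q)$ for all subquotients $Q$ of $R$, compatibly with morphisms, and its action on $\omega_\chi(R)$ is conjugation.
\end{enumerate}
\end{theorem}

\subsection{Filtrations}

Filtrations denoted by $F$ are decreasing, and subquotients carry the induced filtration. The {\bf weight} of a filtered vector space $W$ is $\wt_F(W)=\sum_a a\dim\gr^a_FW$.

\begin{lemma}\label{linalg}
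Let $E$ be a representation of a connected semisimple complex group $G$. Let $\mu$ be a cocharacter of $G$ acting non-trivially on $E$, and let $F^a\subset E$ be the sum of its weight spaces of weight $\geq a$. Fix a flag $0=W_0\subset\dots\subset W_e=E$, and a filtration $\bar F$ on each $W_i/W_{i-1}$, such that
$$\delta:=\sum_{i=1}^e\sum_{j\leq i}\wt_{\bar F}(W_j/W_{j-1})\geq 0.$$
Then the filtrations in the orbit $G\cdot F$ which induce $\bar F$ on $\gr^WE$ are not Zariski dense in that orbit.
\end{lemma}

\begin{proof}
These filtrations form a constructible set. If it is dense, there is a dense open $U\subset G$ such that $xF$ induces $\bar F$ for all $x\in U$.

Let $w$ span the line $\bigotimes_i\det W_i$ in the representation $\bigotimes_i\bigwedge^{\dim W_i}E$. For $x\in U$ we have $\sum_i\wt_{xF}(W_i)=\delta$, so $x^{-1}w\in F^\delta\subset F^0$. Hence the subrepresentation generated by $w$ lies in $F^0$. The weights of $\mu$ on it are non-negative, and their sum is zero because $G$ is semisimple. So they all vanish. It follows that the normal subgroup $G'$ generated by the conjugates of $\mu$ fixes $w$, and therefore preserves every $W_i$. The group $G'$ is connected and semisimple.

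Fix $x\in U$. For $y$ in a dense open subset of $G'$ we have $yx\in U$, so $y$ preserves $\bar F$. Thus every step of $\bar F$ is a representation of $G'$. But $\bar F$ is the filtration defined by the cocharacter $x\mu x^{-1}$ of $G'$, so each of its steps has weight zero. This forces the cocharacter to act trivially on $\gr^WE$, hence on $E$, which is a contradiction.
\end{proof}

\subsection{Galois representations}

The first lemma is due to Faltings (see \cite[\S 2]{L-V}).

\begin{lemma}\label{faltings}
There are only finitely many semisimple $\QQ_p$-representations of $G_K$ of given dimension which, at all places outside a given finite set, are unramified and pure of weight $2$ with integral Frobenius polynomial.
\end{lemma}

\begin{lemma}\label{weights}
Suppose $p$ splits completely in $K$. Let $W$ be a $\QQ_p$-representation of $G_K$ which is de Rham at all $v\mid p$, and unramified and pure of weight $0$ at almost all places. Then
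$$\sum_{v\mid p}\wt D_{\rm dR}(W|_{G_{K_v}})=0.$$
\end{lemma}

\begin{proof}
The sum is the weight at $p$ of the character $\det\operatorname{Ind}_{G_K}^{G_\QQ}W$. This character is Hodge--Tate, so it is a power of the cyclotomic character times a character of finite order. By purity the exponent is zero.
\end{proof}

\section{Weierstrass forms and good reduction}

\subsection{Weierstrass data}

Let $C$ be a smooth projective curve over a perfect field of characteristic different from $2$ and $3$. A {\bf Weierstrass datum} on $C$ is a triple $(\cL,a_4,a_6)$, where $\cL$ is a line bundle, $a_i\in H^0(C,\cL^i)$, and $\Delta=4a_4^3+27a_6^2\neq 0$. It is {\bf minimal} if there is no point at which $a_4$ and $a_6$ vanish to order at least $4$ and $6$ respectively.

We recall some standard facts \cite{M}. The surface $y^2=x^3+a_4x+a_6$ defined by a minimal datum has only rational double points. Its minimal resolution $X$ is an elliptic surface, and every elliptic surface over $C$ arises in this way. One has
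$$\deg\cL=\chi(\cO_X)=n,\qquad \omega_X=f^*(\omega_C\otimes\cL),\qquad N_{\sigma/X}=\cL^{-1},$$
and the topological Euler number of $X$ is $12n$. Every datum with the same generic fibre is obtained from the minimal one by twisting with an effective divisor.

We will also use the following theorem of Artin \cite{Ar}.

\begin{theorem}\label{artin}
Let $R$ be a complete noetherian local ring with perfect residue field, and let $Z\to\Spec R$ be a flat proper family of surfaces with rational double points. There is a finite $R$-algebra $R'$, with $\Spec R'\to\Spec R$ surjective, and a smooth proper algebraic space over $R'$ with a morphism to $Z_{R'}$ which is the minimal resolution on every geometric fibre.
\end{theorem}

\subsection{Base curves and forms}

From now on $g,n\geq 1$. The following two lemmas will allow us to fix the base curve and to work up to isomorphism over $\overline K$.

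\begin{lemma}\label{base}
Only finitely many curves over $K$ occur as the base of an elliptic surface of type $(g,n)$ with good reduction outside $S$.
\end{lemma}

\begin{proof}
The $\ell$-adic cohomology $H^1(C_{\overline K})$ injects into $H^1(X_{\overline K})$, so the Jacobian $J$ of $C$ has good reduction outside $S$. By \cite{F} there are finitely many possibilities for $J$ with its principal polarization. If $g\geq 2$ we conclude by the Torelli theorem.

If $g=1$, then $C$ is a torsor under $J$ carrying the line bundle $\cL$ of degree $n$. Its class therefore comes from $H^1(K,J[n])$. For $v\notin S$, Hensel's lemma gives a point of $X$, hence of $C$, over $K_v^{\rm nr}$. If moreover $v\nmid n$, then $J(K_v^{\rm nr})$ is $n$-divisible, so the class in $H^1(K,J[n])$ is unramified at $v$. There are finitely many such classes.
\end{proof}

\begin{lemma}\label{forms}
An elliptic surface of type $(g,n)$ over $\overline K$ has only finitely many $K$-forms with good reduction outside $S$.
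\end{lemma}

\begin{proof}
The group $A$ of automorphisms of $X_{\overline K}$ which preserve $\sigma$ is finite. Indeed it acts on $C$ preserving the non-empty finite set of critical values, and the kernel of this action has order at most $6$.

We claim that $A$ acts faithfully on $H^*(X_{\overline K},\QQ_2)$. An element $\alpha$ which acts trivially induces on $C$ either the identity or, if $g=1$, a translation. Its Lefschetz number is $12n\neq 0$, so it has a fixed point, and hence induces the identity on $C$. It then acts on the generic fibre through a root of unity, and on $H^0(X,\omega_X)\neq 0$ through the same root of unity. So $\alpha=1$.

Let $X$ and $X'$ be two forms with good reduction outside $S$. For $v\notin S$ with $v\nmid 2$, inertia at $v$ acts trivially on the cohomology of both. By the claim, the cocycle $G_K\to A$ which defines $X'$ from $X$ is trivial on these inertia groups. By Hermite--Minkowski there are finitely many such cocycles.
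\end{proof}

\subsection{Reduction of Weierstrass data}

Fix a curve $C$ of genus $g$ over $K$ with a point $c\in C(K)$, and use $c$ to embed $C$ in its Jacobian $J$. Assume that $S$ contains the places above $6$, and that $C$ extends to a smooth projective curve $\cC$ over $\cO_{K,S}$, with Jacobian $\cJ$.

\begin{lemma}\label{integral}
Let $X\to C$ be an elliptic surface of type $(g,n)$ with good reduction at $v\notin S$. Then its minimal datum extends to a triple $(\cL,a_4,a_6)$ on $\cC_{\cO_v}$ whose reduction is a minimal Weierstrass datum.
\end{lemma}

\begin{proof}
Let $\cX$ be a smooth proper model, with special fibre $X_0$, and let $C_0$ be the special fibre of $\cC_{\cO_v}$. By the N\'eron mapping property $X\to J$ extends to $\cX\to\cJ_{\cO_v}$. This morphism factors through the closed subscheme $\cC_{\cO_v}$, and maps onto it.

Let $\cO$ be the local ring of $\cC_{\cO_v}$ at the generic point of $C_0$. A uniformizer $\pi$ of $\cO_v$ is also a uniformizer of $\cO$. The curve $\cX_\cO$ is regular, proper and flat over $\cO$, and $\sigma$ extends to a section through its smooth locus. Its closed fibre is the generic fibre of $X_0\to C_0$, which is integral and regular. So $\cX_\cO$ is a Weierstrass cubic. In characteristic at least $5$ the singular point of a singular Weierstrass cubic is rational, so such a cubic is not regular. Hence $\cX_\cO$ is smooth.

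Extend $\cL$ to $\cC_{\cO_v}$. By what we have just seen, after replacing $(a_4,a_6)$ by $(\pi^{4k}a_4,\pi^{6k}a_6)$ for a suitable $k\in\ZZ$, the $a_i$ are regular along $C_0$ and $\Delta$ does not vanish identically on $C_0$. Their reduction is a datum of degree $n$ for the generic fibre of $X_0\to C_0$. The minimal datum for this generic fibre has degree $\chi(\cO_{X_0})=n$, since $\chi(\cO)$ is a birational invariant of smooth proper surfaces. So the reduction is minimal.
\end{proof}

\begin{lemma}\label{constj}
The elliptic surfaces of type $(g,n)$ over $C$ with good reduction outside $S$ and constant $j$-invariant have only finitely many $j$-invariants.
\end{lemma}

\begin{proof}
We may assume that $\cO_{K,S}$ is principal and that $j\neq 0,1728$. We have $j=1728\cdot 4a_4^3/\Delta$ and $j-1728=-1728\cdot 27a_6^2/\Delta$. By Lemma \ref{integral}, $v(j)\in 3\ZZ_{\geq 0}$ and $v(j-1728)\in 2\ZZ_{\geq 0}$ for all $v\notin S$. Thus $j=ux^3=1728+u'y^2$, where $x,y\in\cO_{K,S}$ and $u,u'$ lie in a finite set of units. We conclude by Siegel's theorem.
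\end{proof}

\begin{remark}\label{potential}
The conclusion of Lemma \ref{integral} does not by itself imply finiteness. Let $C$ be an elliptic curve with $C(K)$ infinite. Fix a datum $(\cL,a_4,a_6)$ of positive degree in which $a_4$ and $a_6$ have no common zero, and fix $t\in C(K)$ with $2t\neq 0$. For $x\in C(K)$ let $s_x$ be a section of $\cO_C(x)^2$ vanishing at $x+t$ and $x-t$. Outside a finite set of places independent of $x$, the data $(\cL(x),a_4s_x^2,a_6s_x^3)$ have minimal reduction. So the corresponding surfaces have potentially good reduction there, by Theorem \ref{artin}. They fall into infinitely many isomorphism classes, because the two additive fibres move relative to the multiplicative ones.
\end{remark}

\section{Twisted cohomology in a family}\label{twisted}

In this section we work over $\CC$. We fix a curve $C\subset J$ of genus $g$ and write $\Pi=\Pi(J)$. Let $B$ be a smooth irreducible variety, and let $f:\cX\to C\times B$ be a family of elliptic surfaces $X_b$ of type $(g,n)$, with section, which is smooth and projective over $B$. We assume that the family is {\bf admissible}, that is:
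\begin{enumerate}
\item the Kodaira--Spencer map of $\cX\to B$ is not identically zero;
\item the $j$-invariant is either non-constant on every $X_b$, or constant on all of $C\times B$.
\end{enumerate}

For $\chi\in\Pi$ of finite order, the spaces $H_\chi=H^2(X_b,f^*\LL_\chi)$ form a local system on $B$. It is a summand of the cohomology of a finite \'etale cover of $\cX$, so it has a Hodge filtration and a semisimple monodromy Lie algebra.

\subsection{An infinitesimal Torelli theorem}

As in the local Torelli theorem of \cite{LWP}, we study the derivative of the period map through the divisors of holomorphic $2$-forms. After a twist these divisors become general.

\begin{lemma}\label{torelli}
Let $f:X\to C$ be an elliptic surface of type $(g,n)$. Let $\kappa\in H^1(X,T_X)$ be a non-zero class whose image in $H^1(\sigma,N_{\sigma/X})$ vanishes. Then for a general effective divisor $D$ of degree $m=2g-2+n$ on $C$, the image of $\kappa$ in $H^1(X,T_X(f^*D))$ is non-zero.
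\end{lemma}

\begin{proof}
Consider the exact sequence
$$0\to H^1(C,f_*T_X)\to H^1(X,T_X)\to H^0(C,R^1f_*T_X)\to 0$$
and its analogue for $T_X(f^*D)$. If $D$ avoids the support of the torsion of $R^1f_*T_X$, this sheaf injects into its twist by $D$. So we may assume that $\kappa\in H^1(C,f_*T_X)$, and we must show that it survives in $H^1(C,(f_*T_X)(D))$.

The N\'eron model acts on $X$, and its Lie algebra splits the restriction map $f_*T_X\to N_{\sigma/X}$. So $f_*T_X=N_{\sigma/X}\oplus\cT$, where $\cT$ consists of the vector fields tangent to $\sigma$. By hypothesis $\kappa\in H^1(C,\cT)$, and in particular $\cT\neq 0$.

A local section of $\cT$ descends to a vector field on $C$, which determines it and vanishes at the critical values of $f$. Thus $\cT$ is a line bundle of degree at most $2-2g-s$, where $s$ is the number of singular fibres. Since $\cT\neq 0$, the smooth fibres are all isomorphic. Each singular fibre then has Euler number at most $10$, so $10s\geq 12n$ and $s\geq n+1$.

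Put $Q=\omega_C\otimes\cT^{-1}$, so that $\deg Q-m\geq 2g-1$. By Serre duality $\kappa$ is a non-zero linear form on $H^0(C,Q)$, and its image in $H^1(C,\cT(D))$ is its restriction to $H^0(C,Q(-D))$. These subspaces form a vector bundle on $\operatorname{Sym}^mC$. Their union is $H^0(C,Q)$, since every section of $Q$ vanishes on some $D$. So the restriction of $\kappa$ is non-zero for some $D$, and hence for general $D$.
\end{proof}

We call a character $\chi$ of finite order {\bf moving} if the Hodge filtration of $H_\chi$ is not locally constant on $B$.

\begin{proposition}\label{moving}
The proportion of moving characters in $\Pi[\ell]$ tends to $1$ as $\ell\to\infty$.
\end{proposition}

\begin{proof}
Let $\kappa\neq 0$ be a Kodaira--Spencer class of some fibre $X$. It satisfies the hypothesis of Lemma \ref{torelli}, because $\sigma$ deforms with $X$. Put $\eta=\LL_\chi\otimes\cO_C$. The derivative of the Hodge filtration of $H_\chi$ contains the contraction with $\kappa$,
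$$H^0(X,\omega_X\otimes f^*\eta)\to H^1(X,\Omega^1_X\otimes f^*\eta).$$
If $D\in|\omega_C\otimes\cL\otimes\eta|$, then $\Omega^1_X\otimes f^*\eta=T_X(f^*D)$. The contraction of $\kappa$ with the form of divisor $f^*D$ is the class considered in Lemma \ref{torelli}.

Since $m\geq g$, the map $\operatorname{Sym}^mC\to\Pic^mC$ is surjective. So $\chi$ is moving whenever $\eta$ lies outside a certain proper closed subvariety of $\Pic^0C$. The $\ell$-torsion points become equidistributed in $\Pic^0C$ as $\ell\to\infty$, and the proposition follows.
\end{proof}

\subsection{Independence of monodromy}

We call two characters $\chi,\chi'$ of finite order {\bf independent} if no simple ideal of the monodromy Lie algebra of $H_\chi\oplus H_{\chi'}$ acts non-trivially on both summands. The description of the monodromy invariants in the next proof follows \cite{L-S} and \cite{JKLM}.

\begin{proposition}\label{independent}
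There is a thin subset of $\Pi\times\Pi=\Pi(J^2)$ outside of which every pair of characters of finite order is independent.
\end{proposition}

\begin{proof}
{\bf Step 1.} Let $\cV=R^1f_*\CC$. Shrinking $B$ does not change the monodromy groups. So we may assume that the pair $(C\times B,\cV)$ is topologically locally trivial over $B$. Fix $b_0\in B$ and put $\pi=\pi_1(B,b_0)$.

The restriction of $\cV$ to $C\times\{b_0\}$ is the middle extension of a self-dual local system $V$ of rank $2$. Let $P$ be the corresponding perverse sheaf on $J$. If $j$ is not constant, $V$ is irreducible. If $j$ is constant, the monodromy over the whole of $C\times B$ lies in the automorphism group of one elliptic curve. In that case $\cV=\cV_1\oplus\cV_2$, with summands of generic rank one.

In both cases every irreducible summand of $V$ has non-trivial local monodromy at the singular fibres. So its twists have no $H^0$ and no $H^2$, and they have non-zero $H^1$ by the Euler characteristic formula. Thus Theorem \ref{tannaka} applies to $P$ for every $\chi$.

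Let $N_\chi=\omega_\chi(P)$, a representation of $\pi$ dual to $N_{\chi^{-1}}$. In the Leray spectral sequence for $H_\chi$, the terms other than $N_\chi$ have finite monodromy, as they come from classes of components of fibres. So it suffices to prove the proposition with $N_\chi$ in place of $H_\chi$.

{\bf Step 2.} We claim that for $(\chi,\chi')$ outside a thin set the space
$$I=(\End N_\chi\otimes\End N_{\chi'})^\pi$$
is stable under $G_\chi\times G_{\chi'}$.

On $C^4\times B$ take the tensor product of the four pull-backs of $\cV[1]$. Let $\cR$ be its derived direct image on $J^2\times B$ under
$$(x_1,x_2,x_3,x_4)\mapsto(x_1-x_2,\,x_3-x_4).$$
Its restriction $\cR_0$ to $J^2\times\{b_0\}$ is $(P*P^\vee)\boxtimes(P*P^\vee)$. Let $\cK$ be the derived direct image of $\cR$ on $J^2$, and let $\rho:\cK\to\cR_0$ be the restriction morphism. Neither depends on $(\chi,\chi')$.

By the K\"unneth formula, the derived direct image on $B$ of $\cR\otimes\LL_{(\chi,\chi')}$ is the local system $\End N_\chi\otimes\End N_{\chi'}$, placed in degree $0$. Computing $H^0(J^2\times B,\cR\otimes\LL_{(\chi,\chi')})$ through the two projections, we see that $I$ is the image of $\omega_{(\chi,\chi')}(\rho)$.

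By the decomposition theorem, $P*P^\vee$ is the direct sum of the semisimple perverse sheaf $R=\pH^0(P*P^\vee)$ and of shifted perverse sheaves. The latter have no twisted cohomology for $\chi$ outside a thin set. Let $Q\subset R\boxtimes R$ be the image of $\pH^0\cK$ under $\rho$ followed by the projection. By Theorem \ref{GV}, $I=\omega_{(\chi,\chi')}(Q)$ for $(\chi,\chi')$ outside a thin set.

Now $Q$ is a sum of images of morphisms $Q_1\boxtimes Q_2\to R\boxtimes R$, where $Q_1,Q_2$ are simple summands of $R$. Each such morphism is a sum of external products of morphisms $Q_i\to R$. The claim follows from Theorem \ref{tannaka}(2).

{\bf Step 3.} Let $(\chi,\chi')$ be a pair of finite order as in Step 2. Let $\fs$ be the sum of those simple ideals of the monodromy Lie algebra which act non-trivially on both $N_\chi$ and $N_{\chi'}$. We have $\pi$-equivariant embeddings $\iota:\fs\to\End N_\chi$ and $\iota':\fs\to\End N_{\chi'}$.

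The trace form is non-degenerate on $\iota'(\fs)$. So there is a $\pi$-equivariant orthogonal projection $q:\End N_{\chi'}\to\fs$, and we may regard $\iota\circ q$ as an element of $I$. Let $\gamma\in G_\chi$ and $\iota_\gamma=\Ad(\gamma)\circ\iota$. By Step 2 we have $\iota_\gamma\circ q\in I$. Hence $\iota_\gamma$ is $\pi$-equivariant, and therefore
$$[\iota x,\iota_\gamma y]=\iota_\gamma[x,y]\qquad\text{for all }x,y\in\fs.$$
It follows that $d=\iota-\iota_\gamma$ is a homomorphism of Lie algebras, whose image commutes with $\iota_\gamma(\fs)$. Since $\fs=[\fs,\fs]$, this gives $\tr(dx\cdot\iota_\gamma y)=0$, and so
$$\tr(dx\cdot dy)=\tr(\iota x\cdot\iota y)-\tr(\iota_\gamma x\cdot\iota_\gamma y)=0.$$
By Cartan's criterion $d(\fs)$ is solvable, hence zero.

Thus $\iota(\fs)$ commutes with $G_\chi$, and lies in $\End(P)$ by Theorem \ref{tannaka}(1). If $j$ is not constant, $\End(P)=\CC$. If $j$ is constant, $\iota(\fs)$ preserves the two summands of $N_\chi$ defined by $\cV_1$ and $\cV_2$, and so acts by scalars on each. In both cases $\fs$ is abelian, so $\fs=0$.
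\end{proof}

\subsection{Choosing characters}

\begin{lemma}\label{choose}
Let $k\geq 1$ and $\epsilon>0$. There is an integer $N$ such that the following holds for all large primes $\ell$. Let $\tau$ be an automorphism of $\Pi[\ell]$ such that $\tau^i-1$ is invertible for $1\leq i\leq N$, and let $\Omega\subset\Pi[\ell]$ have density at least $\epsilon$. Then $\Omega$ contains $k$ moving, pairwise independent characters which lie in one orbit of $\tau$.
\end{lemma}

\begin{proof}
The thin set of Proposition \ref{independent} is covered by finitely many relations
$$\chi(u_a)\chi'(u'_a)=c_a,\qquad (u_a,u'_a)\neq(0,0),\qquad a=1,\dots,r.$$
Choose $N\geq 2(r+1)k/\epsilon$, and take $\ell$ so large that no pair $(u_a,u'_a)$ vanishes modulo $\ell$.

For each $a$, the homomorphism $\chi\mapsto\chi(u_a)\cdot(\tau^i\chi)(u'_a)$ is trivial on $\Pi[\ell]$ for at most one $i\in\{1,\dots,N\}$. Indeed, suppose it is trivial for both $i$ and $j$, with $i<j$. Since $\tau^j-\tau^i$ is invertible, $u'_a$ vanishes modulo $\ell$, and then so does $u_a$. Let $Z$ be the set of these exceptional $i$, so that $|Z|\leq r$.

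Choose $\chi\in\Pi[\ell]$ uniformly at random. If $0\leq i<j<N$ and $j-i\notin Z$, then $\tau^i\chi$ and $\tau^j\chi$ are independent with probability at least $1-r/\ell$. Together with Proposition \ref{moving}, this shows that with probability tending to $1$, uniformly in $\tau$, all these pairs are independent and $\chi,\dots,\tau^{N-1}\chi$ are distinct and moving.

The expected number of $i<N$ with $\tau^i\chi\in\Omega$ is at least $\epsilon N$. So for large $\ell$ there is a $\chi$ with the properties above for which there are at least $\epsilon N/2\geq(r+1)k$ such $i$. Running through them in increasing order, we can select $k$ of them with no difference in $Z$.
\end{proof}

\section{The $p$-adic picture}\label{padic}

Let $C$, $c$ and $S$ be as in Lemma \ref{integral}, and fix an embedding $K\subset\CC$. Throughout this section we suppose that there are infinitely many elliptic surfaces of type $(g,n)$ over $C$, with good reduction outside $S$, which are pairwise non-isomorphic over $\overline K$. We fix a prime $p\geq 7$ which splits completely in $K$ and lies below no place of $S$.

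\subsection{The family}

Let $T$ be the quasi-projective $\cO_{K,S}$-scheme which parametrizes fibrewise minimal Weierstrass data of degree $n$ on $\cC$, with $\cL$ rigidified along $c$. Each of our surfaces gives a point of $T(K)$, well defined up to $(a_4,a_6)\mapsto(\lambda^4a_4,\lambda^6a_6)$. By Lemma \ref{integral} and weak approximation for $\lambda$, we can choose this point to lie in $T(\cO_v)$ for all $v\mid p$.

The Zariski closure of these points in $T_K$ has an irreducible component $\overline B$ of positive dimension. It is geometrically irreducible, since its $K$-points are dense. Over a smooth dense open subset $B\subset\overline B$, the minimal resolutions of the Weierstrass surfaces form a smooth projective family $\cX\to B$. Let $\Sigma\subset B(K)$ be the set of our points in $B$. We will repeatedly replace $\Sigma$ by a Zariski dense subset. If $\Sigma$ is divided into finitely many parts, then one of them is dense.

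After shrinking $B$, the family $\cX_\CC$ is admissible. Indeed, if its Kodaira--Spencer map vanished, its general fibres would be isomorphic. If all the $X_b$ have constant $j$-invariant, then $j$ is a function on $B$. By Lemma \ref{constj} it takes finitely many values on $\Sigma$, so it is constant.

For a prime $\ell\neq p$, a subscript $\ell$ will denote base change by multiplication by $\ell$ on $J$ or $\cJ$. Thus $X_{b,\ell}\to X_b$ is a geometrically connected \'etale cover, with group $\Gamma=J[\ell](\overline K)$. For $b\in\Sigma$ put
$$H_{\text{\rm\'et}}(b)=H^2(X_{b,\ell}\otimes\overline K,\QQ_p).$$
This is a representation of $\Gamma\rtimes G_K$. A smooth proper model of $X_b$ maps to $\cJ$, so $X_{b,\ell}$ has good reduction at all $v\notin S$ prime to $\ell$. By Lemma \ref{faltings}, the $G_K$-modules $H_{\text{\rm\'et}}(b)$ have finitely many semisimplifications.

\subsection{Period maps}

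The points of $\Sigma$ may accumulate $p$-adically on $\overline B\setminus B$. The next lemma allows us to ignore this.

\begin{lemma}\label{discs}
After replacing $\Sigma$ by a dense subset, there is a finite extension $L$ of $\QQ_p$ with the following property. For each $v\mid p$ there are an integral affinoid $L$-algebra $\cA_v$, a regular dense open subset $U_v\subset\Spec\cA_v$ with a morphism $U_v\to B_{K_v}$, and lifts $y_v(b)\in U_v(L)$ of the points $b\in\Sigma$, such that:
\begin{enumerate}
\item the lifts of every dense subset of $\Sigma$ are Zariski dense in $U_v$;
\item there are a complete noetherian local $\cO_L$-algebra $R_v$ with the same residue field as $L$, a continuous homomorphism $R_v\to\cA_v$, and a smooth proper algebraic space $\cX_v$ over $R_v$ with a morphism to $\cC$, whose pull-back to $U_v$ is that of $\cX$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that, for each $v$, all points of $\Sigma$ have the same reduction in $T$. Let $R$ be the completed local ring of $T_{\cO_v}$ at this point. Apply Theorem \ref{artin} to the Weierstrass family over $R$, obtaining a finite algebra $R'$.

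Every $b\in\Sigma$ lifts to a point of $R'$ over an extension of $\QQ_p$ of bounded degree. There are finitely many such extensions, and we let $L$ contain all of them, for all $v$. We may assume that the lifts factor through a single local factor $R_v$ of $R'\otimes_{\ZZ_p}\cO_L$. They then lie in the affinoid subdomain of the generic fibre of $\operatorname{Spf}R_v$ on which the generators of the maximal ideal have absolute value at most that of a uniformizer of $L$.

The algebra of this affinoid is noetherian. So we can replace $\Sigma$ by a dense subset for which the Zariski closure $\Spec\cA_v$ of the lifts is minimal. Then $\cA_v$ is integral, and (1) holds. Property (1) persists when $\Sigma$ is shrunk further, so we can treat the places $v$ one after the other.

The generic point of $\Spec\cA_v$ maps to $B$. Over it, Artin's family and $\cX$ are minimal resolutions of the same surface. So they agree over a regular dense open subset $U_v$. By (1), the points of $\Sigma$ whose lifts are not in $U_v$ are not dense, and we discard them.
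\end{proof}

Note that $L$ does not depend on $\ell$. Let $L_0$ be its maximal unramified subfield. For each $v\mid p$ choose an isomorphism $\overline L\simeq\CC$ which induces the given embedding on $K\subset K_v$. Fix $b_0\in\Sigma$, and put
$$H=H^2(X_{b_0,\ell}(\CC),\CC)=\bigoplus_{\chi\in\Pi[\ell]}H_\chi.$$
Let $M$, $\mu$, $\check D$ and $\Psi_\CC$ be attached to the family $\cX_\ell\to B$ as in Section \ref{vhs}. Both $M$ and $\mu$ commute with $\Gamma$.

For a $\QQ_p$-representation $W$ of $G_{K_v}$ which is crystalline over $L$, put
$$D_v(W)=D_{{\rm cris},L}(W)\otimes_{L_0}\CC=D_{{\rm dR},L}(W)\otimes_L\CC.$$
This is an exact tensor functor, strict for the Hodge filtration. The space $D_v(W)$ carries a linear automorphism $\varphi$, the $[L_0:\QQ_p]$-th power of the crystalline Frobenius.

We use two comparison theorems for the family $\cX_{v,\ell}$. First, its de Rham cohomology over $\cA_v$ is horizontally and equivariantly isomorphic to the crystalline cohomology of its closed fibre, tensored with $\cA_v$ (\cite{B-O}, \cite{O}). Second, at each $L$-point, this crystalline cohomology with the resulting Hodge filtration is $D_{{\rm cris},L}$ of the \'etale cohomology of the fibre (\cite{C-N}, \cite{BMS}). These theorems apply to our algebraic spaces because the closed fibre is a smooth proper surface, hence a scheme, so that the formal completions are formal schemes; see \cite[\S 2]{CLL}.

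Use the point $y_v(b_0)$ to identify the complexified crystalline cohomology with $H$. We obtain an automorphism $\varphi$ of $H$, and a morphism $\Psi_v$ from $U_v\otimes_L\CC$ to a flag variety of $H$, such that
$$D_v(H_{\text{\rm\'et}}(b))=(H,\varphi,\Psi_v(b))\qquad\text{for all }b\in\Sigma.$$
Here $\Psi_v(b)$ stands for $\Psi_v(y_v(b))$. The identification respects the action of $\Gamma$. We have $\varphi(H_\chi)=H_{\tau_v\chi}$, where the automorphism $\tau_v$ of $\Pi[\ell]$ is induced by a Frobenius element of $L$ acting on $J[\ell]$.

A function on $U_v\otimes_L\CC$ is determined by its Taylor series at $y_v(b_0)$, because $\cA_v$ is a noetherian domain. The Taylor series of $\Psi_v$ is the pull-back of that of $\Psi_\CC$, since both are obtained by solving the Gauss--Manin connection. In particular $\Psi_v$ takes values in $\check D$.

\begin{lemma}\label{nondense}
If $Y\subset\check D$ is closed of codimension greater than $\dim B$, then the set of $b\in\Sigma$ with $\Psi_v(b)\in Y$ is not dense in $B$.
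\end{lemma}

\begin{proof}
Otherwise $\Psi_v$ factors through $Y$, by Lemma \ref{discs}(1). By Theorem \ref{AS} there is a non-zero regular function $h$, on a Zariski neighbourhood of $b_0$ in $B_\CC$, which vanishes on the germ $\Psi_\CC^{-1}(Y)$. By the analytic Nullstellensatz, a power of $h$ lies in the ideal generated by the pull-backs of the equations of $Y$. Hence the pull-back of $h$ to $U_v\otimes_L\CC$ has zero Taylor series, and vanishes. So $h$ vanishes at every point of $\Sigma$ where it is defined. This contradicts the density of $\Sigma$.
\end{proof}

\subsection{The monodromy algebra}

Let $E\subset\End H$ be the algebra spanned by $M\cdot\Gamma$. It decomposes under left multiplication by $\Gamma$ as $E=\bigoplus_\chi E_\chi$, where $E_\chi$ is the span of the image of $M$ in $\End H_\chi$. We let $\Gamma\rtimes G_K$ act on $\End H_{\text{\rm\'et}}(b)$, with $\Gamma$ acting by left multiplication and $G_K$ by conjugation.

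\begin{lemma}\label{algebra}
For every $b\in\Sigma$ there is a $\Gamma\rtimes G_K$-submodule $\cE_b$ of $\End H_{\text{\rm\'et}}(b)$ such that $D_v(\cE_b)=E$ for all $v\mid p$.
\end{lemma}

\begin{proof}
Let $A_b\subset\End H_{\text{\rm\'et}}(b)$ be the algebra of endomorphisms fixed by an open subgroup of the geometric fundamental group of $B$. It is normalized by $G_K$ and by $\Gamma$. Define $\cE_b$ to be the commutant of the algebra of those elements of $A_b$ which commute with $\Gamma$. It is a $\Gamma\rtimes G_K$-submodule. By the double commutant theorem, the same construction in complex Betti cohomology gives the algebra spanned by $\Gamma$ and the connected monodromy group at $b$.

Let $B'\to B_{\overline K}$ be a connected finite \'etale cover on which the algebraic monodromy group is connected. Let $Z$ be a smooth projective compactification of $\cX_\ell\times_B\cX_\ell\times_BB'$, and choose a point of $B'$ above $b$. By the global invariant cycle theorem \cite{D}, $A_b$ is the image of
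$$H^4(Z)(2)\to H^4(X_{b,\ell}\times X_{b,\ell})(2)\to\End H^2(X_{b,\ell}).$$
The same description holds in Betti and de Rham cohomology. The $p$-adic comparison isomorphism is compatible with these maps and with the action of $\Gamma$. Therefore $D_v(\cE_b)$ is the fibre at $b$ of a horizontal algebraic subbundle of $\End H^2_{\rm dR}(\cX_\ell/B)\otimes_K\CC$, whose fibre at $b_0$ is $E$.

In the crystalline trivialization over $U_v\otimes_L\CC$, this subbundle has constant Taylor series. So it is constant, equal to $E$.
\end{proof}

\section{The finiteness theorem}

\subsection{Finiteness over a fixed base curve}

\begin{theorem}\label{geometric}
Let $C$, $c$ and $S$ be as in Lemma \ref{integral}. The elliptic surfaces of type $(g,n)$ over $C$ with good reduction outside $S$ fall into finitely many isomorphism classes over $\overline K$.
\end{theorem}

\begin{proof}
Suppose not, and keep the notation of Section \ref{padic}.

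{\bf Step 1: the choice of $\ell$.} By the Euler characteristic formula, $\dim H_\chi\leq 12n+4g$ for all $\chi$. So $\dim E_\chi\leq e:=(12n+4g)^2$. Put
$$k=e^2+\dim B+1,\qquad \epsilon=\frac{1}{2e^2+1},$$
and let $N$ be given by Lemma \ref{choose}. The endomorphism $\tau_v^i-1$ is invertible unless $\ell$ divides the number of points of $\cJ$ over the degree $i$ extension of the residue field of $L$. So we can fix a prime $\ell\neq p$ for which Lemma \ref{choose} applies to every $\tau_v$.

{\bf Step 2: semisimplification.} For $b\in\Sigma$ let $\cW_\bullet(b)$ be the socle filtration of the $\Gamma\rtimes G_K$-module $\cE_b$. Its length is at most $e$. Indeed, over $\overline\QQ_p$ the module $\cE_b$ is a direct sum indexed by the Galois orbits of characters of $\Gamma$, and the summand indexed by the orbit of $\chi$ has length at most $\dim E_\chi$.

Since the $H_{\text{\rm\'et}}(b)$ have finitely many semisimplifications, the Jordan--H\"older factors of the $\cE_b$ as $G_K$-modules lie in a finite set. The same then holds for their factors as $\Gamma\rtimes G_K$-modules, since $G_K$ has finite index in this group. So there is a dense subset $\Sigma'\subset\Sigma$ on which the graded module $\gr^{\cW}\cE_b$ has constant isomorphism class. Call this class $\overline\cE=\bigoplus_{i=1}^e\overline\cE_i$.

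{\bf Step 3: the choice of $v$ and of the characters.} For $v\mid p$ and $\chi\in\Pi[\ell]$ put
$$\delta_{v,\chi}=\sum_{i=1}^e\sum_{j\leq i}\wt D_v(\overline\cE_j)_\chi.$$
Each $\overline\cE_j$ is a subquotient of $\End H_{\text{\rm\'et}}(b)$, so it is pure of weight $0$. By Lemma \ref{weights} we have $\sum_{v,\chi}\delta_{v,\chi}=0$. Fix a place $v$ with $\sum_\chi\delta_{v,\chi}\geq 0$.

The jumps of the Hodge filtration of $\End H$ lie between $-2$ and $2$, so the $\delta_{v,\chi}$ are integers of absolute value at most $2e^2$. Hence the set $\Omega$ of characters with $\delta_{v,\chi}\geq 0$ has density at least $\epsilon$. By Lemma \ref{choose}, it contains moving, pairwise independent characters $\chi_1,\dots,\chi_k$ in one orbit of $\tau_v$.

{\bf Step 4: the orbits.} The adjoint group $M^{\rm ad}$ acts by conjugation on each $E_\chi$. Since $\mu$ normalizes $M$, it acts on $E$ through a cocharacter of $M^{\rm ad}$. This action is non-trivial on $E_{\chi_a}$. For otherwise $M$ would preserve the Hodge filtration of $H_{\chi_a}$, and $\chi_a$ would not be moving.

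Let $O_a$ be the $M$-orbit of the Hodge filtration of $E_{\chi_a}$. By independence, each simple factor of $M$ acts non-trivially on at most one of the $H_{\chi_a}$. So $M$ acts transitively on $O_1\times\dots\times O_k$. The natural map
$$\theta:\check D\to O_1\times\dots\times O_k$$
is thus an equivariant map of homogeneous spaces, and taking inverse images under $\theta$ preserves codimension.

{\bf Step 5: the dimension count.} Put $\overline E=D_v(\overline\cE)$, with its Hodge filtration $\bar F$. Let $\Xi$ be the variety of pairs consisting of a flag $W_\bullet$ in $E_{\chi_1}$ and a graded isomorphism $\gr^WE_{\chi_1}\simeq\overline E_{\chi_1}$. Every such pair is induced by a linear isomorphism $E_{\chi_1}\simeq\overline E_{\chi_1}$, so $\dim\Xi\leq e^2$.

For each $a$, fix a power of $\varphi$ which carries $E_{\chi_1}$ to $E_{\chi_a}$ and $\overline E_{\chi_1}$ to $\overline E_{\chi_a}$. Through it, a point $\xi\in\Xi$ determines a flag in $E_{\chi_a}$ and an isomorphism of the associated graded space with $\overline E_{\chi_a}$. Let $Y_a(\xi)\subset O_a$ be the set of filtrations which induce $\bar F$ under this isomorphism. Since $\delta_{v,\chi_a}\geq 0$, Lemma \ref{linalg} gives $\dim Y_a(\xi)\leq\dim O_a-1$. So the constructible set
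$$\bigcup_{\xi\in\Xi}Y_1(\xi)\times\dots\times Y_k(\xi)$$
has codimension at least $k-e^2>\dim B$ in $O_1\times\dots\times O_k$. Let $Y\subset\check D$ be the inverse image of its closure under $\theta$.

Now let $b\in\Sigma'$. By Lemma \ref{algebra}, $D_v(\cW_\bullet(b))$ is a flag in $E$, stable under $\varphi$ and $\Gamma$. An isomorphism $\gr^{\cW}\cE_b\simeq\overline\cE$ identifies the associated graded space with $\overline E$, compatibly with $\varphi$ and $\Gamma$. It carries the filtration induced by $\Psi_v(b)$ to $\bar F$. Restricting these data to $E_{\chi_1}$ gives a point $\xi\in\Xi$ such that
$$\theta(\Psi_v(b))\in Y_1(\xi)\times\dots\times Y_k(\xi).$$
Thus $\Psi_v(b)\in Y$ for all $b$ in the dense set $\Sigma'$. This contradicts Lemma \ref{nondense}.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{base} we may fix the base curve $C$. By Lemma \ref{forms} it suffices to prove finiteness up to isomorphism over $\overline K$. For this we may replace $K$ by a finite extension and enlarge $S$. So we may assume that $C$ has a rational point, that it has good reduction outside $S$, and that $S$ contains the places above $6$. Theorem \ref{geometric} now applies.
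\end{proof}

\end{document}
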